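\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\x}{\mathfrak{x}}
\newcommand{\Uq}{\mathcal{U}_q(\g)}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Pk}{\mathcal{P}_k}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}

\title{Faithful Braid Group Representations from Quantum Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $R$-matrix of a non-trivial finite-dimensional simple $\Uq$-module $V$ defines a faithful representation of the braid group $B_n$ on $V^{\otimes n}$ for every $n$, with the possible exception of certain multiples of the weight of a standard module in types $A$, $C$ and $G_2$. In types $B$, $D$, $E$ and $F$ there are no exceptions. We express a matrix coefficient on $V^{\otimes n}$ as a two-particle intersection polynomial of arcs. We then show that the extreme terms of this polynomial cannot cancel, even though its variables are all specialised to powers of $q$. It follows that braid groups are linear over $\Z[q^{\pm1}]$.
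\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The aim of this paper is to show that a single finite-dimensional module over a quantum group is almost always enough to distinguish braids. More precisely, let $\g$ be a complex simple Lie algebra and let $V$ be the simple $\Uq$-module with dominant highest weight $\lambda\neq0$, where $q$ is an indeterminate. The $R$-matrix of $V$ defines representations
\[
\rho_n\colon B_n\longrightarrow \GL(V^{\otimes n}),
\]
and we will prove that they are all injective unless $(\g,\lambda)$ belongs to one of three explicit families.

The question of whether quantum representations of braid groups are faithful goes back to Jones \cite{Jon87}. One reason for asking it is that a kernel would give knots which quantum invariants fail to detect \cite{Big02,Ito15}. The simplest non-trivial part of $\rho_n$ is the Burau representation, which is unfaithful for $n\geq5$ \cite{Big99}.

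The known positive results use more freedom than a fixed pair $(\g,V)$ provides. Bar-Natan \cite{BN96} separated braids using all the Lie algebras $\mathfrak{gl}_N$ and all their modules. The asymptotic faithfulness theorems for mapping class groups \cite{And06,FWW02} also use infinite families of representations. Bigelow \cite{Big01} and Krammer \cite{Kra02} proved that Lawrence's two-particle representation \cite{Law90} is faithful, but their proofs treat its two parameters independently. This representation occurs in tensor powers of the generic Verma module of $\mathcal U_q(\mathfrak{sl}_2)$ \cite{JK11}, in the two-parameter Birman--Murakami--Wenzl algebra \cite{Zin01} and in the two-parameter Links--Gould algebra \cite{MW13}. Once $(\g,V)$ is fixed only one parameter is left. To our knowledge, there was no pair $(\g,V)$ for which every $\rho_n$ was known to be faithful.

\subsection*{Faithfulness for a Fixed Module}
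We number the fundamental weights $\omega_i$ as in Bourbaki and write $\nu_2$ for the $2$-adic valuation. Our main result is:

\begin{thm}\label{thm:main}
The representation $\rho_n$ is faithful for every $n\geq2$, even as a projective representation, except possibly in the following cases:
\begin{enumerate}[label=(\roman*)]
\item $\g=\mathfrak{sl}_{r+1}$ and $\lambda=k\omega_1$ or $\lambda=k\omega_r$;
\item $\g=\mathfrak{sp}_{2r}$ with $r\geq3$, and $\lambda=k\omega_1$ with $\nu_2(k)<\nu_2(r-1)$;
\item $\g$ is of type $G_2$ and $\lambda=k\omega_1$ with $k$ odd.
\end{enumerate}
\end{thm}

The theorem covers the vector representation of $\mathfrak{so}_N$ for every $N\geq5$, the four-dimensional representation of $\mathfrak{sp}_4$, and the adjoint representation of every $\g\neq\mathfrak{sl}_2$. It has the following two consequences.

\begin{cor}\label{cor:linear}
The braid group $B_n$ embeds in $\GL_{4^n}(\Z[q^{\pm1}])$.
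\end{cor}

\begin{cor}\label{cor:links}
Suppose that $(\g,\lambda)$ is not one of the exceptions in Theorem~\ref{thm:main}. For any two distinct braids $b_1,b_2\in B_n$ there is a braid $b\in B_n$ such that the framed Reshetikhin--Turaev invariant of $(\g,V)$ distinguishes the closures of $b_1b$ and $b_2b$.
\end{cor}

\subsection*{A Criterion in the Tensor Square}
Theorem~\ref{thm:main} is deduced from a criterion which only involves classical representation theory. Let $L(\mu)$ denote the simple $\g$-module of highest weight $\mu$. For $\beta=\sum m_h\alpha_h$ with $m_h\in\Z_{\geq0}$, we define
\[
\operatorname{depth}(\beta)=\sum_{(\lambda,\alpha_h)\neq0}m_h,
\qquad
d(\beta)=(\varrho,\beta)-\tfrac12(\beta,\beta)\in\Z,
\]
where $\varrho$ is the half-sum of the positive roots.

\begin{thm}\label{thm:criterion}
Suppose that $\beta$ has depth two, that $d(\beta)>0$ and that either
\begin{enumerate}[label=(\alph*)]
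\item $L(2\lambda-\beta)$ occurs in $S^2L(\lambda)$, or
\item $L(2\lambda-\beta)$ occurs in $\Lambda^2L(\lambda)$ and $\nu_2(d(\beta))<\nu_2(2(\lambda,\beta))$.
\end{enumerate}
Then $\rho_n$ is faithful as a projective representation for every $n\geq2$.
\end{thm}

\subsection*{Leading Terms of Intersection Polynomials}
We follow Bigelow's strategy \cite{Big01} of writing a matrix coefficient as a signed sum of monomials, indexed by pairs of crossings of two arcs. Bigelow shows that the lexicographically largest monomials have the same sign. This is not enough after specialisation, because a monomial which is lower in the first variable can catch up in the second.

The new ingredient is Lemma~\ref{lem:domination}. It shows that any pair of crossings is dominated by a single crossing, taken twice, in all the exponents \emph{simultaneously}. The extreme terms can then be controlled for every positive weighting of the variables. The proof develops Bigelow's winding number argument, and uses labels similar to the curve diagram labels of Ito and Wiest \cite{IW15}. The condition $d(\beta)>0$ says that the weighting supplied by the quantum group is positive.

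\subsection*{The Remaining Cases}
We do not decide cases (i)--(iii). Case (i) contains the Jones and coloured Jones representations and the representations of the Hecke algebra. For $\mathfrak{sl}_2$ the only element of depth two is $2\alpha$, and $d(2\alpha)=-2$ has the wrong sign. In cases (ii) and (iii) the weighting is positive, but our argument does not exclude extreme terms of opposite signs.

\subsection*{Summary of Sections}
\begin{description}
\item[Section~\ref{sec:module}] We define two-particle families and the module which is universal for them.
\item[Section~\ref{sec:arcs}] We construct such a family from arcs and compute a matrix coefficient.
\item[Section~\ref{sec:leading}] We prove that this coefficient detects intersections after specialisation.
\item[Section~\ref{sec:quantum}] We find two-particle families in subquotients of $V^{\otimes n}$ and prove Theorem~\ref{thm:criterion}.
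\item[Section~\ref{sec:square}] We check the criterion and prove Theorem~\ref{thm:main} and its corollaries.
\end{description}

\subsection*{Notation}
Short roots have squared length $2$. We work over an algebraic closure $\K$ of $\C(q)$. The quantum group has generators $E_i,F_i,K_i^{\pm1}$, with $K_iF_jK_i^{-1}=q^{-(\alpha_i,\alpha_j)}F_j$ and
\[
\Delta(E_i)=E_i\otimes K_i+1\otimes E_i,\qquad
\Delta(F_i)=F_i\otimes1+K_i^{-1}\otimes F_i.
\]
We use Sweedler notation without summation signs, and $h\rhd x=h_{(1)}xS(h_{(2)})$ is the adjoint action. The Artin generators of $B_n$ are $\sigma_1,\dots,\sigma_{n-1}$.

\section{The Two-Particle Module}\label{sec:module}

In this section we isolate a few rules which hold both for arcs in a punctured disc and for vectors in $V^{\otimes n}$. They determine the action of the Artin generators, and so they let us compare the two settings.

Let $R=\Z[q_1^{\pm1},q_2^{\pm1},\tau^{\pm1}]$. For $1\leq k<n$, let $\Pk$ be the partition of $\{1,\dots,n\}$ into the block $\{k,k+1\}$ and singletons. Given vectors $A_{lm}$, we write $A(I,J)=\sum_{l\in I,\,m\in J}A_{lm}$, and we omit the braces around singletons.

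\begin{defn}\label{def:family}
Let $W$ be an $R$-module with endomorphisms $\sigma_1,\dots,\sigma_{n-1}$. A \emph{two-particle family} in $W$ consists of vectors $A_{lm},B_{lm}$, for $1\leq l,m\leq n$, such that
\begin{equation}\label{eq:P0}
A_{ml}=B_{lm},\qquad B_{ml}=\tau^2A_{lm}\qquad\text{for }l<m,
\end{equation}
and such that, for all $k$ and all $I,J\in\Pk$,
\begin{align}
\sigma_kA(I,J)&=A(I,J), & \sigma_kB(I,J)&=B(I,J),\label{eq:P1}\\
\sigma_kA(I,k+1)&=q_2A(I,k), & \sigma_kB(I,k+1)&=q_1B(I,k),\label{eq:P2}\\
\sigma_kA_{k+1,k+1}&=q_1q_2A_{kk}, & \sigma_kB_{k+1,k+1}&=q_1q_2B_{kk}.\label{eq:P3}
\end{align}
\end{defn}

Let $\M$ be the $R$-module generated by symbols $A_{lm},B_{lm}$ subject to \eqref{eq:P0}. It is free of rank $n^2+n$, with a basis formed by all the $A_{lm}$ and the $B_{ll}$.

\begin{lem}\label{lem:basis}
For each $k$, the following elements form a basis of $\M$:
\begin{enumerate}[label=(\alph*)]
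\item $A(I,J)$ and $B(I,I)$ for $I,J\in\Pk$;
\item $A(I,k+1)$ and $B(I,k+1)$ for $I\in\Pk$;
\item $A_{k+1,k+1}$ and $B_{k+1,k+1}$.
\end{enumerate}
Modulo the span $\M_k$ of \textup{(a)} and \textup{(b)}, we have
\begin{equation}\label{eq:congruence}
A_{kk}\equiv B_{k+1,k+1},\qquad B_{kk}\equiv\tau^2A_{k+1,k+1}.
\end{equation}
\end{lem}

\begin{proof}
Summing \eqref{eq:P0} over two distinct blocks shows that every $B(I,J)$ lies in the span of (a). Hence $\M_k$ contains $A(I,m)$ and $B(I,m)$ for all $I\in\Pk$ and all $m$. To see that the listed elements span $\M$, it remains to consider $A_{k+1,m}$ and $B_{k+1,m}$ for $m\neq k+1$. If $m\neq k$, they lie in $\M_k$ by \eqref{eq:P0}. If $m=k$, we have
\begin{align*}
-A_{kk}&\equiv A_{k+1,k}=B_{k,k+1}\equiv-B_{k+1,k+1},\\
-B_{kk}&\equiv B_{k+1,k}=\tau^2A_{k,k+1}\equiv-\tau^2A_{k+1,k+1}.
\end{align*}
This also proves \eqref{eq:congruence}. The list has $n(n-1)+2(n-1)+2=n^2+n$ elements, so it is a basis.
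\end{proof}

We define $\sigma_k$ on $\M$ by imposing \eqref{eq:P1}--\eqref{eq:P3} on this basis. Any two-particle family in $W$ then gives a linear map $\M\to W$ which commutes with every $\sigma_k$. We also define a linear form $\varphi_k\colon\M\to R$ by
\[
\varphi_k(\M_k)=0,\qquad\varphi_k(A_{k+1,k+1})=1,\qquad\varphi_k(B_{k+1,k+1})=\tau.
\]

\begin{prop}\label{prop:spectrum}
We have $\varphi_k\circ\sigma_k=q_1q_2\tau\,\varphi_k$, and the characteristic polynomial of $\sigma_k$ on $\M$ is
\[
(z-1)^{n(n-1)}(z+q_1)^{n-1}(z+q_2)^{n-1}\left(z^2-q_1^2q_2^2\tau^2\right).
\]
\end{prop}

\begin{proof}
The elements (a) are fixed. Modulo their span, \eqref{eq:P2} shows that the elements (b) are multiplied by $-q_2$ and $-q_1$ respectively. Modulo $\M_k$, equations \eqref{eq:P3} and \eqref{eq:congruence} give
\[
\sigma_kA_{k+1,k+1}\equiv q_1q_2B_{k+1,k+1},\qquad
\sigma_kB_{k+1,k+1}\equiv q_1q_2\tau^2A_{k+1,k+1}.
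\]
Both statements follow.
\end{proof}

In particular $\sigma_k$ is invertible, so words in the $\sigma_k^{\pm1}$ act on $\M$. We shall not need to check the braid relations on $\M$.

\section{Arcs and Intersection Polynomials}\label{sec:arcs}

In this section we construct a two-particle family in twisted homology, and identify $\varphi_k$ with an intersection number. This is a two-particle case of the contour models of \cite{Law90,FW91,SV91}. We give the details because our two particles may have different monodromies.

\subsection{The homological family}
Let $D=\{z\in\C\mid\operatorname{Im}z\leq1\}\setminus\{1,\dots,n\}$. We regard $B_n$ as the group of isotopy classes of diffeomorphisms of $D$ which are the identity near $\partial D$ and outside a bounded set. The generator $\sigma_k$ is the anticlockwise half twist along the open segment $N_k=(k,k+1)$.

Let $C=\{(x,y)\in D^2\mid x\neq y\}$, and let $C^\partial$ be the subset where $x$ or $y$ lies on $\partial D$. Put $\Phi(z)=\sum_{m=1}^n\arg(z-m)$. Let $\widetilde C\to C$ be the covering whose fibre over $(x,y)$ is the set of choices of values of
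\[
\Phi(x),\qquad\Phi(y),\qquad\Theta=\arg(x-y).
\]
The deck transformations which add $2\pi$ to these values are denoted by $q_1$, $q_2$ and $\tau^2$ respectively. A braid preserves the three corresponding winding numbers of loops in $C$. It therefore has a unique lift which is the identity over pairs of points near $\partial D$. Thus $B_n$ acts $R$-linearly on
\[
\mathcal H=H_2\big(\widetilde C,\widetilde C^\partial;\Z\big)\otimes_{\Z[q_1^{\pm1},q_2^{\pm1},\tau^{\pm2}]}R.
\]

For an interval $I=\{l,\dots,m\}$ and a width $0<\eta<\frac12$, let $\gamma_I$ be the following U-shaped arc, with its corners rounded. It descends from $\partial D$ along $\operatorname{Re}z=l-\eta$, runs to the right along $\operatorname{Im}z=-1-\eta$, and returns to $\partial D$ along $\operatorname{Re}z=m+\eta$. On these arcs we use the \emph{standard branch} of $\Phi$, in which every argument lies in $(-\frac{3\pi}2,\frac\pi2)$.

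\begin{defn}
Suppose that the interval $I$ contains the interval $J$ or is disjoint from it. Choose $\gamma_J$ with smaller width than $\gamma_I$. We define two classes in $\mathcal H$ by lifting products of arcs, using the standard branch of $\Phi$:
\begin{align*}
A[I,J]&\colon\quad x\in\gamma_I,\quad y\in\gamma_J,\quad\Theta\in(-\tfrac{3\pi}2,\tfrac\pi2);\\
B[I,J]&\colon\quad y\in\gamma_I,\quad x\in\gamma_J,\quad\Theta\in(-\tfrac\pi2,\tfrac{3\pi}2).
\end{align*}
Both products are oriented with the arc of $x$ first.
\end{defn}

These branches of $\Theta$ exist because a point of $\gamma_I$ is never directly above a point of $\gamma_J$. The classes do not depend on the widths.

\begin{prop}\label{prop:homfamily}
The classes $A_{lm}=A[l,m]$ and $B_{lm}=B[l,m]$ form a two-particle family. Moreover, $A(I,J)=A[I,J]$ and $B(I,J)=B[I,J]$ whenever $I\in\Pk$ and $J$ is a block of $\Pk$ or a singleton.
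\end{prop}

\begin{proof}
Let $l<m$. The classes $A_{ml}$ and $B_{lm}$ lift the same product, and on both of them $\Theta\in(-\frac\pi2,\frac\pi2)$. The classes $A_{lm}$ and $B_{ml}$ also lift the same product, with $\Theta$ in $(-\frac{3\pi}2,-\frac\pi2)$ and $(\frac\pi2,\frac{3\pi}2)$ respectively. This gives \eqref{eq:P0}.

Now push the middle of $\gamma_{\{k,k+1\}}$ upwards between the two punctures until it lies on $\partial D$. The result consists of $\gamma_k$, an interval of $\partial D$ and $\gamma_{k+1}$, and the interval contributes nothing to relative homology. This homotopy avoids the other arc and respects the chosen branches, provided that the other arc surrounds a single puncture or is a wider copy of $\gamma_{\{k,k+1\}}$. Splitting first $\gamma_J$ and then $\gamma_I$ proves the last assertion.

We may take $\sigma_k$ to fix the arcs $\gamma_I$, $I\in\Pk$, pointwise. This gives \eqref{eq:P1}. Next, $\sigma_k(\gamma_{k+1})$ is isotopic to $\gamma_k$ inside a wider copy of $\gamma_{\{k,k+1\}}$, by an isotopy which slides its endpoints one unit to the left. To identify the resulting lift of a product, we follow the corner formed by the two initial points. An initial point which slides passes leftwards above the puncture $k$, so its value of $\Phi$ ends $2\pi$ above the standard branch. The two initial points keep their order on $\partial D$, so $\Theta$ does not change. Each moving copy of $x$ therefore contributes $q_1$, and each moving copy of $y$ contributes $q_2$. This gives \eqref{eq:P2} and \eqref{eq:P3}.
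\end{proof}

\subsection{The intersection formula}
Fix $k$. Let $T\colon[0,1]\to D$ be a smoothly embedded arc with its ends on $\partial D$. Suppose that $T$ meets $N_k$ at the points $z_i=T(s_i)$, where $s_1<\dots<s_\ell$, and that $T$ is vertical near these points and near its ends. The function
\[
Q(s,s')=\frac{T(s')-T(s)}{s'-s},\qquad Q(s,s)=\dot T(s),
\]
is continuous, symmetric and nowhere zero on $[0,1]^2$. It therefore has a continuous argument $\theta(s,s')$, which is also symmetric.

\begin{defn}\label{def:labels}
Using a continuous branch of $\Phi$ along $T$, we define the integers
\[
a_i=\frac{\Phi(z_i)-\Phi(z_1)}{2\pi},\qquad
r_i=\frac{\theta(s_i,s_i)}{\pi}+\frac12,\qquad
w_{ij}=\frac{\theta(s_i,s_j)}\pi\quad(i\neq j).
\]
Put $e_{ii}=r_i$, and put $e_{ij}=w_{ij}$ and $e_{ji}=w_{ij}+1$ for $i<j$. The \emph{intersection polynomial} of $T$ with $N_k$ is
\[
P_k(T)=\sum_{i,j=1}^{\ell}(-1)^{r_i+r_j}\,q_1^{a_i}q_2^{a_j}\tau^{e_{ij}}.
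\]
\end{defn}

The parity of $r_i$ records whether $T$ crosses $N_k$ upwards or downwards at $z_i$.

\begin{prop}\label{prop:formula}
Let $\mathbf b$ be a word representing $b\in B_n$ and let $I\in\Pk$. If $T$ is as above and is isotopic to $b(\gamma_I)$, then $\varphi_k(\mathbf b\,A(I,I))$ is equal to $P_k(T)$ up to multiplication by a monomial.
\end{prop}

\begin{proof}
The surface $(N_k\times N_k)\cap C$ is closed in $C$ and disjoint from $C^\partial$. We co-orient it by the upward direction in each factor. Each component of its preimage in $\widetilde C$ has an intersection number with relative cycles, and a given cycle meets only finitely many components. The values $\Phi(x)$, $\Phi(y)$ and $\Theta$ are constant on each component. We give the component the weight
\[
q_1^{(\Phi(x)-\Phi_0)/2\pi}\;q_2^{(\Phi(y)-\Phi_0)/2\pi}\;\tau^{1+\Theta/\pi},
\]
where $\Phi_0$ is the value of the standard branch on $N_k$. The weighted sum of the intersection numbers is an $R$-linear form on $\mathcal H$.

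This form vanishes on the image of $\M_k$, since the arcs $\gamma_I$ with $I\in\Pk$ miss $N_k$. Each of $A_{k+1,k+1}$ and $B_{k+1,k+1}$ has a single intersection point, which is positive and has $\Theta=-\pi$ and $\Theta=0$ respectively. Hence the form pulls back to $\varphi_k$ under $\M\to\mathcal H$.

The image of $\mathbf b\,A(I,I)$ in $\mathcal H$ is represented by a lift of $T\times T^+$, where $T^+=T+\delta\ii\dot T$ is the push-off to the left and $\delta>0$ is small. Its intersection points are $(T(s_i),T^+(s_j))$. Such a point has sign $(-1)^{r_i+r_j}$, and the exponents of $q_1$ and $q_2$ there are $a_i$ and $a_j$ up to additive constants. For the exponent of $\tau$, write
\[
T^+(s')-T(s)=Q(s,s')\,G(s,s'),\qquad
G(s,s')=s'-s+\delta\ii\,\frac{\dot T(s')}{Q(s,s')}.
\]
On a fixed neighbourhood of the diagonal we have $\operatorname{Im}G>0$. Outside it we have $\operatorname{Re}G\neq0$ once $\delta$ is small. So $G$ has a continuous argument in $(-\frac\pi2,\frac{3\pi}2)$. At $(s_i,s_j)$ this argument is $0$, $\frac\pi2$ or $\pi$ according as $i<j$, $i=j$ or $i>j$. Thus $\Theta/\pi$ equals $e_{ij}$ up to an additive constant.
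\end{proof}

\section{Leading Terms}\label{sec:leading}

In this section we prove that $P_k(T)$ detects essential intersections even after specialisation to one variable. We use two standard consequences of the bigon criterion \cite[Sections 1.2.4 and 1.2.7]{FM12}:
\begin{itemize}
\item If $T$ meets $N_k$ in the least possible number of points, then no subarc of $T$ between distinct crossings is homotopic in $D$, relative to its ends, to a subarc of $N_k$.
\item If an arc joining two punctures can be isotoped off each of several disjoint arcs with ends on $\partial D$, then it can be isotoped off their union.
\end{itemize}

\subsection{Domination by a single crossing}
Throughout this subsection $T$ meets $N_k$ minimally.

\begin{lem}\label{lem:domination}
If $i\neq j$ and $w_{ij}\geq r_i$, then there is a crossing $z_m$ with $a_m>a_i$ and $r_m\geq w_{ij}+1$.
\end{lem}

\begin{proof}
Reversing $T$ replaces $\theta$ by $\theta+\pi$ and preserves the differences between the labels $a$. We may therefore assume that $i<j$. For $s>s_i$ put
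\[
\zeta(s)=\log|T(s)-z_i|+\ii\,\theta(s_i,s),
\]
so that $T(s)=z_i+e^{\zeta(s)}$. The curve $\zeta$ is embedded. As $T$ is vertical near $z_i$, the curve $\zeta$ starts as a horizontal ray coming from the left at height $h_0=\pi(r_i-\frac12)$.

Put $h=\pi w_{ij}$, so that $h>h_0$. The component of $N_k\setminus\{z_i\}$ containing $z_j$ lifts to a horizontal ray $L$ at height $h$, unbounded to the left, and $\zeta(s_j)\in L$. Let $s_m>s_i$ be the first parameter at which $\zeta$ meets $L$.

Choose $M$ so large that the closed disc of radius $e^{-M}$ about $z_i$ contains no puncture and meets $T$ only in its vertical diameter. Let $\Gamma$ be the closed curve which follows $\zeta$ from $-M+\ii h_0$ to $\zeta(s_m)$, follows $L$ leftwards to $-M+\ii h$, and then descends vertically to its starting point. It is simple by the choice of $s_m$. It lies in the half-plane $\operatorname{Re}\zeta\geq-M$ and runs downwards along the boundary of this half-plane, so it is oriented anticlockwise.

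The direction of $\dot\zeta(s)$ is $\theta(s,s)-\theta(s_i,s)$, which is initially zero. Hence the first part of $\Gamma$ turns through the angle $\theta(s_m,s_m)-h$. The exterior angles at the three corners are $\pm\frac\pi2$, $\frac\pi2$ and $\frac\pi2$. The theorem of turning tangents now gives $\theta(s_m,s_m)-h\in\{\frac\pi2,\frac{3\pi}2\}$. Thus $r_m\geq w_{ij}+1$.

Let $\Gamma'$ be the image of $\Gamma$ under $\zeta\mapsto z_i+e^\zeta$. It is freely homotopic in $\C\setminus\{1,\dots,n\}$ to the loop which follows $T$ from $z_i$ to $z_m$ and returns along $N_k$. Since $\Phi$ is constant along $N_k$, the total winding number of this loop around the punctures is $a_m-a_i$. By the argument principle, it is also the number of points inside $\Gamma$ which are mapped to punctures. If there were none, the loop would be null-homotopic in $\C\setminus\{1,\dots,n\}$, and hence in $D$. This contradicts minimality, so $a_m>a_i$.
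\end{proof}

\begin{prop}\label{prop:nonzero}
Let $m_1,m_2,d$ be positive integers and let $\epsilon=\pm1$. Suppose that
\begin{equation}\label{eq:parity}
\epsilon=1\qquad\text{or}\qquad\nu_2(d)<\nu_2(m_1+m_2).
\end{equation}
If $\ell\geq1$, then $P_k(T)$ is non-zero under the specialisation
\begin{equation}\label{eq:special}
q_1=q^{-m_1},\qquad q_2=q^{-m_2},\qquad\tau=\epsilon q^{-d}.
\end{equation}
\end{prop}

\begin{proof}
The term indexed by $(i,j)$ has degree $E(i,j)=m_1a_i+m_2a_j+de_{ij}$ in $q^{-1}$. We claim that if $(i,j)$ maximises $E$, then
\begin{equation}\label{eq:max}
a_i=a_j\qquad\text{and}\qquad r_i=r_j=e_{ij}.
\end{equation}
This is clear if $i=j$. Otherwise $e_{ij}\leq w_{ij}+1$. Choose $p\in\{i,j\}$ with $a_p=\max(a_i,a_j)$. If $w_{ij}\geq r_p$, then Lemma~\ref{lem:domination} gives a crossing $z_m$ with $E(m,m)>E(i,j)$, which is impossible. Therefore $e_{ij}\leq w_{ij}+1\leq r_p$, and so $E(i,j)\leq E(p,p)$. Equality must hold, which forces $a_i=a_j$ and $e_{ij}=r_p$. Now either index may serve as $p$, and \eqref{eq:max} follows.

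By \eqref{eq:max}, a term of maximal degree has sign $\epsilon^{r_i}$ and degree $(m_1+m_2)a_i+dr_i$. If $\nu_2(d)<\nu_2(m_1+m_2)$, this degree determines the parity of $r_i$. In both cases of \eqref{eq:parity}, all terms of maximal degree therefore have the same sign.
\end{proof}

\subsection{The kernel of a two-particle representation}

\begin{thm}\label{thm:central}
Regard $\K$ as an $R$-algebra by \eqref{eq:special}, where $m_1,m_2,d$ are positive integers and \eqref{eq:parity} holds. Let $W$ be a representation of $B_n$ over $\K$ which is spanned by a two-particle family. If $\mu=q_1q_2\tau$ is an eigenvalue of $\sigma_1$ on $W$, then the kernel of $W$ is central in $B_n$.
\end{thm}

\begin{proof}
Let $\pi\colon\M\otimes_R\K\to W$ be the surjection given by the family. The generators of $B_n$ are conjugate, so $\mu$ is an eigenvalue of every $\sigma_k$ on $W$. By Proposition~\ref{prop:spectrum}, it is a simple root of the characteristic polynomial of $\sigma_k$ on $\M\otimes_R\K$. Hence $\sigma_k-\mu$ is invertible on $\ker\pi$. Since $\varphi_k\circ(\sigma_k-\mu)=0$, the form $\varphi_k$ factors through $W$.

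Suppose that $b$ acts trivially on $W$, and let $\mathbf b$ be a word representing it. For all $k$ and all $I\in\Pk$ we then have, after specialisation,
\[
\varphi_k(\mathbf b\,A(I,I))=\varphi_k(A(I,I))=0.
\]
By Propositions~\ref{prop:formula} and~\ref{prop:nonzero}, the arc $b(\gamma_I)$ can be isotoped off $N_k$. Thus $b^{-1}(N_k)$ can be isotoped off each $\gamma_I$ with $I\in\Pk$, and so off their union.

The arc $b^{-1}(N_k)$ joins two distinct punctures. The only complementary region with two punctures is the disc cut off by $\gamma_{\{k,k+1\}}$, and up to isotopy $N_k$ is the only embedded arc joining them there. Hence $b$ preserves the isotopy class of $N_k$ and commutes with $\sigma_k$. This holds for all $k$, so $b$ is central.
\end{proof}

\section{Braided Tensor Products and Weight Spaces}\label{sec:quantum}

In this section we filter each weight space of depth two in $V^{\otimes n}$ so that the quotients are spanned by two-particle families. We then prove Theorem~\ref{thm:criterion}.

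\subsection{The $R$-matrix}
Let $v\in V$ be a highest weight vector and put $\Omega=v^{\otimes n}$. Let $\check R$ be the braiding on $V\otimes V$, and normalise it as $\sigma=q^{-(\lambda,\lambda)}\check R$. We use the following standard facts; see \cite[Chapter 8]{KS97} and \cite[Section 2]{LR97}.
\begin{enumerate}[label=(R\arabic*)]
\item The map $\sigma$ commutes with $\Uq$. If $w$ has weight $\lambda-\gamma$, then
\[
\sigma(v\otimes w)=q^{-(\lambda,\gamma)}\,w\otimes v.
\]
\item Suppose that $L(2\lambda-\beta)$ occurs in $S^2L(\lambda)$ or in $\Lambda^2L(\lambda)$, and put $\epsilon=1$ or $\epsilon=-1$ accordingly. Then $\sigma$ has an eigenvector of weight $2\lambda-\beta$ with eigenvalue $\epsilon q^{-2(\lambda,\beta)-d(\beta)}$.
\end{enumerate}
Fact (R2) is the usual eigenvalue $\epsilon q^{C(2\lambda-\beta)/2-C(\lambda)}$ of $\check R$, where $C(\nu)=(\nu,\nu+2\varrho)$, after normalisation.

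In this section $B_n$ acts through $\sigma$. This action fixes $\Omega$, so a braid which acts by a scalar acts trivially. It is therefore enough to prove that this action is faithful.

\subsection{Operators attached to the tensor factors}
Let $\Pi_0$ be the set of nodes $h$ with $(\lambda,\alpha_h)=0$. Let $H$ be the Hopf subalgebra generated by all the $K_i^{\pm1}$ and by the $F_h$ with $h\in\Pi_0$. Its elements of non-zero weight annihilate every tensor power of $v$. For $i\notin\Pi_0$ put
\[
X_i=H\rhd F_i.
\]
Since $F_h\rhd x=F_hx-K_h^{-1}xK_hF_h$, this space lies in the subalgebra generated by the $F$'s.

For $x\in X_i$ we have
\begin{equation}\label{eq:coaction}
\Delta(x)=x\otimes1+\delta(x),\qquad\delta(x)=x_{(-1)}\otimes x_{(0)}\in H\otimes X_i.
\end{equation}
Indeed this holds for $F_i$, and it is preserved by the action of $H$ because
\[
\Delta(h\rhd x)=h_{(1)}x_{(1)}S(h_{(3)})\otimes h_{(2)}\rhd x_{(2)}.
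\]
Coassociativity gives $(\Delta\otimes\id)\delta=(\id\otimes\delta)\delta$. If $x$ has weight $-\gamma$, then $\delta(x)$ is the sum of $K_\gamma^{-1}\otimes x$ and of terms whose first factor has strictly negative weight. It follows that the map
\[
c\colon X_i\otimes X_j\to X_j\otimes X_i,\qquad
c(x\otimes y)=(x_{(-1)}\rhd y)\otimes x_{(0)},
\]
is triangular with respect to the weight of $x$, with non-zero multiples of the flip on the diagonal. It is therefore bijective in each total weight.

\begin{defn}
Let $\Delta_k(u)$ denote the action of $u\in\Uq$ on the first $k$ factors of $V^{\otimes n}$, with $\Delta_0$ the counit. For $x\in X_i$ we put
\[
x^{[k]}=\Delta_k(x)-\Delta_{k-1}(x).
\]
\end{defn}

By \eqref{eq:coaction}, the operator $x^{[k]}$ acts by $x_{(-1)}$ on the first $k-1$ factors and by $x_{(0)}$ on the $k$th factor. In particular, on a tensor whose first $k-1$ factors equal $v$,
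\begin{equation}\label{eq:vacuum}
x^{[k]}\text{ acts as }q^{-(k-1)(\lambda,\alpha_i)}x\text{ on the $k$th factor.}
\end{equation}

The next lemma says that these operators satisfy the relations of a braided tensor product \cite{Maj95} inside an ordinary one. Realisations of this kind are studied in \cite{FSW03}, and are used in \cite{CL22} to match operators in $\mathcal U_q(\mathfrak{sl}_2)^{\otimes n}$ with curves on a punctured sphere.

\begin{lem}\label{lem:operators}
Let $x\in X_i$ and $y\in X_j$.
\begin{enumerate}
\item If $l<m$, then $x^{[m]}y^{[l]}=(x_{(-1)}\rhd y)^{[l]}\,(x_{(0)})^{[m]}$.
\item If $I\in\Pk$, then $\sigma_k$ commutes with $\sum_{l\in I}x^{[l]}$.
\item We have $\sigma_ky^{[k+1]}\Omega=q^{-2(\lambda,\alpha_j)}y^{[k]}\Omega$ and
\[
\sigma_kx^{[k+1]}y^{[k+1]}\Omega=q^{-2(\lambda,\alpha_i+\alpha_j)}x^{[k]}y^{[k]}\Omega.
\]
\end{enumerate}
\end{lem}

\begin{proof}
For $p\leq m-1$ and $h\in H$, the identity $hy=(h_{(1)}\rhd y)h_{(2)}$ gives
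\[
\Delta_{m-1}(h)\,\Delta_p(y)=\Delta_p(h_{(1)}\rhd y)\,\Delta_{m-1}(h_{(2)}).
\]
Subtract the case $p=l-1$ from the case $p=l$, take $h=x_{(-1)}$, and multiply by $x_{(0)}$ acting on the $m$th factor. The coassociativity of $\delta$ then gives (1). Statement (2) holds because $\sigma_k$ commutes with $\Delta_p(x)$ for every $p\neq k$. Statement (3) follows from \eqref{eq:vacuum} and (R1).
\end{proof}

\subsection{Weight spaces of depth two}
Let $\beta$ have depth two. Modulo the simple roots in $\Pi_0$ we can write $\beta\equiv\alpha_i+\alpha_j$, where $i,j\notin\Pi_0$ may be equal. Put
\[
m_1=2(\lambda,\alpha_i),\qquad m_2=2(\lambda,\alpha_j),\qquad q_1=q^{-m_1},\qquad q_2=q^{-m_2}.
\]
Then $m_1$ and $m_2$ are positive integers with sum $2(\lambda,\beta)$.

\begin{prop}\label{prop:filtration}
The weight space $W\subset V^{\otimes n}$ of weight $n\lambda-\beta$ has a filtration $0=W_0\subseteq\dots\subseteq W_p=W$ by $B_n$-submodules with the following property. Each $W_s/W_{s-1}$ is spanned by a two-particle family with parameters $(q_1,q_2,\tau_s)$, where $\tau_s\in\K^\times$.
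\end{prop}

\begin{proof}
Let $Z$ be the subspace of weight $-\beta$ in $X_i\otimes X_j$. It is finite-dimensional, and $c^2$ is an automorphism of it. For a tensor $\xi=\sum x\otimes y$, write $\xi^{[l,m]}=\sum x^{[l]}y^{[m]}$. For $\xi\in Z$ put
\[
A_{lm}(\xi)=\xi^{[l,m]}\Omega,\qquad B_{lm}(\xi)=(c\xi)^{[l,m]}\Omega.
\]
These vectors satisfy \eqref{eq:P1}--\eqref{eq:P3} by parts (2) and (3) of Lemma~\ref{lem:operators}. By part (1),
\begin{equation}\label{eq:exchange}
A_{ml}(\xi)=B_{lm}(\xi),\qquad B_{ml}(\xi)=A_{lm}(c^2\xi)\qquad\text{for }l<m.
\end{equation}

We claim that they span $W$. In a monomial in the $F$'s applied to $v$, we can move each $F_h$ with $h\in\Pi_0$ to the right, using $F_hx=F_h\rhd x+K_h^{-1}xK_hF_h$, until it annihilates $v$. Hence $V$ is spanned by products of homogeneous elements of the spaces $X_{i'}$, $i'\notin\Pi_0$, applied to $v$. A tensor product of such vectors which lies in $W$ involves exactly two of these elements, one from $X_i$ and one from $X_j$. By \eqref{eq:vacuum} it is a multiple of $\xi^{[l,m]}\Omega$, where $l\leq m$ and $\xi$ lies in $Z$ or in $cZ$. This proves the claim.

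Choose a basis $\xi_1,\dots,\xi_p$ of $Z$ in which $c^2$ is upper triangular, with diagonal entries $\tau_s^2$. Let $W_s$ be the span of the $A_{lm}(\xi_u)$ and $B_{lm}(\xi_u)$ with $u\leq s$. Suppose inductively that $W_{s-1}$ is a submodule. By \eqref{eq:exchange}, the vectors attached to $\xi_s$ form a two-particle family in $W/W_{s-1}$. Their span is the image of $\M\otimes_R\K$, so it is a submodule, and hence so is $W_s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Put $\epsilon=1$ in case (a) and $\epsilon=-1$ in case (b). Let $d=d(\beta)$ and $\tau=\epsilon q^{-d}$, so that \eqref{eq:parity} holds. Tensoring the eigenvector of (R2) with $v^{\otimes(n-2)}$ shows that $\mu=q_1q_2\tau$ is an eigenvalue of $\sigma_1$ on $W$. It is therefore an eigenvalue on some $W_s/W_{s-1}$.

As $\mu\notin\{1,-q_1,-q_2\}$, Proposition~\ref{prop:spectrum} gives $\tau_s^2=\tau^2$. Definition~\ref{def:family} only involves the square of this parameter, so we may take $\tau_s=\tau$. By Theorem~\ref{thm:central}, a braid $b$ which acts trivially on $V^{\otimes n}$ is central.

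Finally, the vectors $F_i^{[l]}\Omega$ are linearly independent. By Lemma~\ref{lem:operators}, each $\sigma_k$ preserves their span and has determinant $-q_1$ on it. Hence $b$ has exponent sum zero. The centre of $B_n$ is generated by a positive braid, so $b=1$.
\end{proof}

\section{Summands of the Tensor Square}\label{sec:square}

In this section we find a weight $\beta$ satisfying Theorem~\ref{thm:criterion} for every pair $(\g,\lambda)$ outside the three families. We then deduce the corollaries.

\subsection{Summands of depth two}
Depth defines a grading $\g=\bigoplus\g_m$ in which $\g_0$ is a Levi subalgebra. The negative part is generated by $\g_{-1}=\bigoplus_{i\notin\Pi_0}\x_i$. Here $\x_i$ is the simple $\g_0$-module of highest weight $-\alpha_i$ generated by the Chevalley generator $f_i$.

\begin{lem}\label{lem:summands}
Let $\beta$ have depth two, and suppose that it is not twice a simple root.
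\begin{enumerate}
\item If $-\beta$ is a highest weight of $S^2\g_{-1}$, then $L(2\lambda-\beta)$ occurs in $S^2L(\lambda)$.
\item If $-\beta$ is a highest weight of $\g_{-2}$, then $L(2\lambda-\beta)$ occurs in $\Lambda^2L(\lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $L=L(\lambda)$. We grade modules by depth below $\lambda$ or $2\lambda$, as appropriate, and we suppress twists by these characters of $\g_0$. For a $\g_0$-module $Y$, let $[Y]$ be the multiplicity of the simple module of highest weight $-\beta$.

The module $L$ is the quotient of the parabolic Verma module $U(\g_{<0})v$ by the submodule generated by the highest weight vectors $f_i^{\langle\lambda,\alpha_i^\vee\rangle+1}v$, for $i\notin\Pi_0$. These have depth at least two, and those of depth two have weight $-2\alpha_i$. Therefore
\[
L_1=\g_{-1},\qquad[L_2]=[S^2\g_{-1}]+[\g_{-2}],
\]
and the same formulas hold for $L(2\lambda)$.

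In depths zero and one, $S^2L$ agrees with its summand $L(2\lambda)$. Moreover $(S^2L)_2=L_2\oplus S^2\g_{-1}$. So the multiplicity of $L(2\lambda-\beta)$ in $S^2L$ is
\[
[(S^2L)_2]-[L(2\lambda)_2]=[S^2\g_{-1}].
\]

The module $\Lambda^2L$ starts in depth one with $\g_{-1}$. The depth two part of the submodule generated by this layer is a quotient of $\g_{-1}\otimes\g_{-1}$. So the multiplicity of $L(2\lambda-\beta)$ in $\Lambda^2L$ is at least
\[
[L_2]+[\Lambda^2\g_{-1}]-[\g_{-1}\otimes\g_{-1}]=[\g_{-2}].\qedhere
\]
\end{proof}

For a positive root $\gamma$ we have $d(\gamma)=\frac12(\gamma,\gamma)(\operatorname{ht}\gamma^\vee-1)$. Hence
\begin{equation}\label{eq:root}
d(\gamma)>0\quad\text{for every positive root $\gamma$ which is not simple.}
\end{equation}

\begin{lem}\label{lem:positive}
Let $\lambda=k\omega_i$. If $-\beta\neq-2\alpha_i$ is a highest weight of $S^2\x_i$, then $d(\beta)>0$.
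\end{lem}

\begin{proof}
A highest weight of $\x_i\otimes\x_i$ is the sum of $-\alpha_i$ and a weight of $\x_i$. Hence $\beta=\alpha_i+\gamma$ for a root $\gamma\neq\alpha_i$ of depth one. The simple reflection $s_i$ satisfies $s_i\varrho=\varrho-\alpha_i$, so
\[
d(\beta)=(\varrho-\alpha_i,\gamma)-\tfrac12(\gamma,\gamma)=d(s_i\gamma).
\]
The root $s_i\gamma$ is positive. By \eqref{eq:root} we are done unless it is a simple root $\alpha_h$. In that case $\gamma=\alpha_i+\alpha_h$, since $\gamma$ has depth one. The weight space of $S^2\x_i$ of weight $-\beta$ is then spanned by $f_i\cdot[f_h,f_i]$. This vector lies in the simple submodule generated by $f_i^2$, so $-\beta$ is not a highest weight.
\end{proof}

\begin{lem}\label{lem:list}
Let $\lambda=k\omega_i$. Then $S^2\x_i$ is reducible unless $i$ is an end node of $A_r$, the last node of $B_r$ with $r\geq2$, the first node of $C_r$ with $r\geq3$, or the short node of $G_2$.
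\end{lem}

\begin{proof}
For a subdiagram of $\Pi_0$, let $Y$ be the simple module which $f_i$ generates over the corresponding semisimple subalgebra. Its highest weight has coefficients $-\langle\alpha_i,\alpha_h^\vee\rangle$. For reasons of weight, a highest weight vector of $S^2Y$ is also a highest weight vector for $\g_0$. It is therefore enough to find a subdiagram for which $S^2Y$ is reducible.

If $i$ has two neighbours, they form a subdiagram $A_1\times A_1$. Then $Y=Y_1\otimes Y_2$, and $S^2Y$ has the proper non-zero summand $\Lambda^2Y_1\otimes\Lambda^2Y_2$. If $i$ has a neighbour $h$ with $\langle\alpha_i,\alpha_h^\vee\rangle\leq-2$, this node gives an $\mathfrak{sl}_2$-module of dimension at least three, whose symmetric square is reducible.

In each of the other cases outside the stated list, we can choose $Y$ to carry an invariant quadratic form:
\begin{itemize}
\item For an end node in type $D$ or $E$, take the path from the neighbour of $i$ to the branch node, together with the two other neighbours of the branch node. Then $Y$ is the vector representation of $\mathfrak{so}_{2m}$ for some $m\geq3$.
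\item For the first node of $B_r$ with $r\geq3$, and for the long end of $F_4$, take the vector representation of $\mathfrak{so}_{2r-1}$ and of $\mathfrak{so}_5$ respectively.
\item For the short end of $F_4$, take the spin representation of $\mathfrak{so}_7$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that at least two nodes lie outside $\Pi_0$. Choose two of them, $i$ and $j$, joined by a path whose interior lies in $\Pi_0$. The sum of the simple roots on this path is a root, so $[\x_i,\x_j]\neq0$. Let $-\beta$ be a highest weight of this $\g_0$-module. Then $\beta$ is a root of depth two, so $d(\beta)>0$ by \eqref{eq:root}. Moreover $-\beta$ is a highest weight of $\x_i\otimes\x_j\subset S^2\g_{-1}$. By Lemma~\ref{lem:summands}(1), case (a) of Theorem~\ref{thm:criterion} applies.

Now let $\lambda=k\omega_i$. If $S^2\x_i$ is reducible, then case (a) applies by Lemmas~\ref{lem:summands}(1) and~\ref{lem:positive}. By Lemma~\ref{lem:list}, three families remain outside type $A$. In each of them we let $\beta$ be the lowest root of depth two, so that $-\beta$ is a highest weight of $\g_{-2}$:
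\[
\begin{array}{c|c|c|c|c}
\g&\lambda&\beta&d(\beta)&2(\lambda,\beta)\\\hline
B_r&k\omega_r&\alpha_{r-1}+2\alpha_r&2&4k\\
C_r&k\omega_1&2\alpha_1+\dots+2\alpha_{r-1}+\alpha_r&2(r-1)&4k\\
G_2&k\omega_1&2\alpha_1+\alpha_2&4&4k
\end{array}
\]
By Lemma~\ref{lem:summands}(2), case (b) of Theorem~\ref{thm:criterion} applies whenever $\nu_2(d(\beta))<\nu_2(4k)$. This always holds in the first row. It holds in the second row when $\nu_2(k)\geq\nu_2(r-1)$, and in the third row when $k$ is even.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary~\ref{cor:linear}]
Take the four-dimensional module in type $B_2$. The quasi-$R$-matrix and its inverse preserve tensor products of the integral forms of simple modules \cite{Lus93}. Hence the normalised braiding $\sigma$ and its inverse have entries in $\Z[q^{\pm1}]$. The resulting representation is faithful by Theorem~\ref{thm:main}.
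\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:links}]
Let $\rho_n$ be defined by the unnormalised braiding $\check R$, and specialise $q$ to a transcendental real number greater than $1$. By Theorem~\ref{thm:main}, the operator $u=\rho_n(b_1)-\rho_n(b_2)$ is non-zero.

For such $q$ the module $V$ is unitary for the compact real form, $\check R$ is self-adjoint, and the quantum trace $\tr_q$ is positive and faithful on intertwiners \cite[Chapter 2]{NT13}. Hence $\tr_q(uu^*)>0$. We have $u^*=\rho_n(\bar b_1)-\rho_n(\bar b_2)$, where the bar denotes a braid word read backwards. Therefore $\tr_q(u\rho_n(b))\neq0$ for $b=\bar b_1$ or for $b=\bar b_2$. This trace is the difference between the invariants of the closures of $b_1b$ and $b_2b$.
\end{proof}

\end{document}
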